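\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{assump}{Assumption}
\renewcommand{\theassump}{A-\arabic{assump}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\title{Spherical integrals of arbitrary rank with outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

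\begin{document}

\begin{abstract}
We consider the spherical integral $\int\exp(\frac{\beta N}{2}\Tr(AUBU^*))\,dU$ over the orthogonal or the unitary group, with no restriction on the ranks of $A$ and $B$. Its logarithm is then of order $N^2$, whereas an \emph{outlier} contributes at order $N$. We compute this contribution for arbitrary compactly supported limiting spectra and at any coupling. The $i$-th largest eigenvalue of $A$ is paired with the $i$-th largest eigenvalue of $B$, and every pair contributes the same explicit function. The known formulas for finite and sublinear rank are the case where one limiting spectrum is a Dirac mass.

We show that the corresponding eigenvectors undergo a phase transition, and we obtain an exact equivalent in the localized phase. We then prove a Large Deviation Principle (LDP) for the largest eigenvalues of non-critical models of coupled random matrices, which include the two-matrix model and models with an external source of full rank.
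\end{abstract}
\maketitle
\noindent {\sl Math. Subj. Class.:} Primary 60F10, 60B20, Secondary 15B52.

\section{Introduction}

\subsection*{The model}
Let $\beta\in\{1,2\}$ and $\theta=\beta/2$. Let $dU$ be the Haar probability measure on $O(n)$ if $\beta=1$ and on $U(n)$ if $\beta=2$. For $\ba,\bb\in\R^n$ put $A=\diag(\ba)$, $B=\diag(\bb)$ and
\begin{equation}\label{def-I}
I_N(\ba,\bb)=\int \exp\big(\theta N\Tr(AUBU^*)\big)\,dU .
\end{equation}
The dimension $n$ is read from the vectors and is always equivalent to $N$. Using two letters allows us to delete eigenvalues without changing the coupling. Coordinates are listed in decreasing order, and $\ba^{>k}=(a_{k+1},\dots,a_n)$. The empirical measures of $\ba$ and $\bb$ converge to compactly supported measures $\mu$ and $\nu$, called the bulks. An outlier is an eigenvalue that keeps a positive distance from the support of its bulk.

If $A$ has finite rank, $\log I_N$ is of order $N$ and its limit depends on the outliers of $B$. If both ranks are proportional to $N$, then $\log I_N$ is of order $N^2$ and its limit depends on $\mu$ and $\nu$ only. An outlier still changes $\log I_N$ by an amount of order $N$. This is the scale that decides where the extreme eigenvalues lie in any model whose density contains $I_N$, but it is lost in the error term of the $N^2$ asymptotics. The aim of this article is to compute it.

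\subsection*{Motivations and related work}
Guionnet and Ma\"\i da \cite{GM05} treated the case where $A$ has rank one and found that only one extreme eigenvalue of $B$ matters. Ma\"\i da, Najim and P\'ech\'e \cite{MNP} related the finite rank case to the large deviations of weighted empirical means with outliers. They suggested that further outliers come into play as the rank grows, and left open how. Guionnet and Husson \cite{GH} answered the question for finite rank, and Husson and Ko \cite{HK} for rank $o(N)$. For extensive rank, the leading order was predicted by Matytsin \cite{Mat} and established by Guionnet and Zeitouni \cite{GZ}; see also \cite{Gui,BGH,MM}. To our knowledge the effect of outliers had not been determined in that regime.

The LDP for the largest eigenvalue of a single invariant ensemble goes back to \cite{BDG}. Integrals of finite rank have since given LDPs for deformed Wigner matrices \cite{Mai,McK} and for sums of matrices in generic position \cite{GM20}. Polynomials in independent Gaussian matrices were treated recently in \cite{GHR}. In all these models the matrices involved are independent. For a general potential with an external source, the largest eigenvalue was studied by Baik and Wang \cite{BW} when the source has finite rank. The eigenvalue density of a model with a source of full rank, or of the two-matrix model $\exp(-\theta N\Tr(V_1(M_1)+V_2(M_2)-M_1M_2))$, contains an integral of extensive rank. For these models large deviations were known for the empirical measures \cite{Gui}.

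Several ideas below come from mathematical physics. The differential identity of Lemma \ref{ode} is the Dunkl-type equation of Berg\`ere and Eynard \cite{BE}. The function $G$ defined below is the mixed correlator of the two-matrix model, whose link with the spectral curve is known there \cite{Eyn}. Kazakov and Kostov \cite{KK} derived, without proof, the effective action of a pair of eigenvalues in the Hermitian two-matrix model; it agrees with our rate function in the localized phase. For $\beta=2$, our formula can be guessed by applying the tangent method \cite{CS} to non-intersecting Brownian bridges. That picture is not available for $\beta=1$, and we do not use it.

\subsection*{Presentation of the results}
Under the weight in \eqref{def-I}, the squared entries of $U$ define a coupling of the two spectra. It converges to a measure $\pi$ with marginals $\mu$ and $\nu$ (Proposition \ref{coupling}). For $a$ and $b$ to the right of the two supports, set
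\begin{equation}\label{def-G}
G(a,b)=\int\frac{\pi(dx,dy)}{(a-x)(b-y)}
\end{equation}
and
\begin{equation}\label{def-J}
\begin{gathered}
J(a,b)=ab-1-\int\log(a-x)\,\mu(dx)-\int\log(b-y)\,\nu(dy)-\cA(a,b),\\
\cA(a,b)=\mathrm{Area}\,\{(x,y):\ x\ge a,\ y\ge b,\ G(x,y)>1\}.
\end{gathered}
\end{equation}

\subsubsection*{The contribution of the outliers (Theorem \ref{main})}
For every $k=o(N)$,
$$
\frac1{\theta N}\log\frac{I_N(\ba,\bb)}{I_N(\ba^{>k},\bb^{>k})}=\sum_{i=1}^kJ(a_i,b_i)+o(k).
$$
No regularity is required of $\mu$ and $\nu$, and the coupling need not be small. The remaining eigenvalues may include further outliers.

\subsubsection*{The phase transition (Theorem \ref{fine})}
Suppose that $a_1\to a$ and $b_1\to b$ are isolated. If $G(a,b)>1$, the mean squared overlap of the two eigenvectors is $O(1/N)$. If $G(a,b)<1$, it converges to $1-G(a,b)$, and we compute the ratio above, for $k=1$, up to a factor $1+o(1)$.

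\subsubsection*{Large deviations (Theorem \ref{ldp})}
Consider matrices coupled along a finite graph, with general potentials and with sources that may have outliers. If the equilibrium measures are unique and non-critical, the largest eigenvalues satisfy a joint LDP at speed $N$, with a rate function built from $J$. In particular they converge to the edges when the sources have no outliers. Both hypotheses are checked for the convex two-matrix model in Proposition \ref{convex}.

We compute the contribution of the eigenvalues at the two ends of the spectra. Outliers inside a gap of $\mu$ or $\nu$ may be present, but we do not compute their own contribution.

\subsection*{Outline of the article}
We never estimate $I_N$ itself to precision $e^{o(N)}$. We view it as a function of the single variable $a_1$. It is then a sum of positive terms that solve a linear differential system with nonnegative couplings, and its growth rate is determined as in renewal theory. Either a Malthusian exponent exists, and it solves $G(a_1,\cdot)=1$, or the growth is carried by the largest eigenvalue of $B$.

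Section \ref{s:main} states and proves the main theorem. Section \ref{s:fine} studies the phase transition. The LDP is established in Section \ref{s:ldp}, and Section \ref{s:ex} contains examples. The convergence of the coupling is proved in Appendix \ref{app}.

\section{The spherical integral with outliers}\label{s:main}

\subsection{Notations}
For a compactly supported probability measure $\mu$, let $r_\mu$ be the maximum of its support and let $c_*\mu$ be its image under $x\mapsto cx$. Set
$$
L_\mu(x)=\int\log(x-y)\,\mu(dy)\quad(x\ge r_\mu),\qquad \Sigma(\mu)=\iint\log|x-y|\,\mu(dx)\mu(dy),
$$
and $g_\mu=L_\mu'$ on $(r_\mu,\infty)$.

We write $\la\cdot\ra$ for the mean under the probability measure proportional to the integrand of \eqref{def-I}. Put $X=UBU^*$ and $P_{ij}=\la|U_{ij}|^2\ra$. The matrix $(P_{ij})$ is doubly stochastic. The function $\log I_N$ is symmetric in $(\ba,\bb)$, invariant under permutations of the coordinates, and convex in each of its two arguments. Moreover
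\begin{equation}\label{lip}
\frac1{\theta N}\frac{\partial\log I_N}{\partial a_i}=\la X_{ii}\ra\in[\min\bb,\max\bb].
\end{equation}

\subsection{A preliminary analysis: The simplest example}
Take $\ba=(a,0,\dots,0)$ and $\bb=(b,0,\dots,0)$ with $a,b>0$. Then $I_N=\E e^{\theta NabT}$, where $T=|U_{11}|^2$ has the Beta$(\theta,\theta(n-1))$ law under $dU$. By Laplace's method,
\begin{equation}\label{beta}
\frac1{\theta N}\log\E e^{-\theta N\tau(1-T)}\longrightarrow
\begin{cases}-\tau&\text{if }0\le\tau\le1,\\ -1-\log\tau&\text{if }\tau\ge1.\end{cases}
\end{equation}
If $ab\le1$ the two outliers do not interact. If $ab>1$ they contribute $ab-1-\log(ab)$, and $T$ concentrates at $1-1/(ab)$. Here $G(a,b)=1/(ab)$, and one checks that \eqref{def-J} gives the right value in both regimes. The general statement amounts to replacing $1/(ab)$ by \eqref{def-G}.

\subsection{Assumptions and main results}

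\begin{assump}\label{A1}
The vectors $\ba=\ba^N$ and $\bb=\bb^N$ belong to $[-K,K]^n$, where $K$ is fixed and $n/N\to1$. Their empirical measures converge weakly to $\mu$ and $\nu$.
\end{assump}

We shall use the theorem of Guionnet and Zeitouni \cite{GZ} in the following form (see also \cite{Gui,BGH}). There is a function $\cI$, the same for $\beta=1$ and $\beta=2$, and weakly continuous on pairs of measures carried by any fixed compact interval, such that (\ref{A1}) implies
\begin{equation}\label{GZ}
\frac1{\theta N^2}\log I_N(\ba,\bb)\longrightarrow\cI(\mu,\nu).
\end{equation}

\begin{prop}\label{coupling}
For $0<t<1$, the functional
$$
S_t(\rho)=\int\frac{x^2\,\rho(dx)}{2t(1-t)}-\Sigma(\rho)-\cI\big((\tfrac1t)_*\mu,\rho\big)-\cI\big(\rho,(\tfrac1{1-t})_*\nu\big)
$$
has a unique minimizer $\rho_t$ among compactly supported probability measures. Under (\ref{A1}),
$$
\pi_N=\frac1N\sum_{i,j}P_{ij}\,\delta_{(a_i,b_j)}
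$$
converges weakly to a probability measure $\pi$ with marginals $\mu$ and $\nu$. This measure depends only on $(\mu,\nu)$. It is characterized by the identity, valid for large $z$ and $w$,
\begin{equation}\label{G-flow}
1-G(z,w)=\exp\left(-\int_0^1\!\!\int\frac{\rho_t(dx)\,dt}{\big((1-t)z+tw-x\big)^2}\right).
\end{equation}
\end{prop}

The family $(\rho_t)$ is Matytsin's flow from $\mu$ to $\nu$, and convergence results of this type appear in \cite{Gui,BGH}. Since we need arbitrary $\mu$ and $\nu$ as well as formula \eqref{G-flow}, a proof is given in Appendix \ref{app}.

On $(r_\mu,\infty)\times(r_\nu,\infty)$ the function $G$ is continuous, strictly decreasing in each variable, and at most $1/((a-r_\mu)(b-r_\nu))$. Therefore
$$
\omega(a)=\inf\{b>r_\nu:\ G(a,b)\le1\}
$$
is continuous and nonincreasing, and tends to $r_\nu$ at infinity. It follows that $\cA(a,b)=\int_a^\infty(\omega(x)-b)_+\,dx$ is finite, and that
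\begin{equation}\label{dJ}
\partial_aJ(a,b)=\max(b,\omega(a))-g_\mu(a).
\end{equation}
The same formula holds for $\partial_bJ$ after exchanging the roles of $\mu$ and $\nu$.

\begin{theo}\label{main}
The function $J$ extends to a locally Lipschitz function on $[r_\mu,\infty)\times[r_\nu,\infty)$. Extend it to $\R^2$ by $J(a,b)=J(a\vee r_\mu,b\vee r_\nu)$. If (\ref{A1}) holds and $1\le k=o(N)$, then
\begin{equation}\label{peel}
\frac1{\theta N}\log\frac{I_N(\ba,\bb)}{I_N(\ba^{>k},\bb^{>k})}=\sum_{i=1}^kJ(a_i,b_i)+o(k).
\end{equation}
\end{theo}

\begin{rem}[Uniformity]\label{unif}
Proposition \ref{coupling} and Theorem \ref{main} hold along every sequence satisfying (\ref{A1}). They are therefore uniform over bounded vectors whose empirical measures lie within a given distance $\eta_N\to0$ of $\mu$ and $\nu$, and over $k\le\eta_NN$. In particular they are uniform under bounded changes of $o(N)$ eigenvalues.
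\end{rem}

\begin{rem}[Smallest eigenvalues]
Since $I_N(-\ba,-\bb)=I_N(\ba,\bb)$, the theorem applied to the reflected spectra gives the contribution of the smallest eigenvalues. The two contributions add up, because deleting $o(N)$ eigenvalues preserves (\ref{A1}).
\end{rem}

\subsection{Proof of Theorem \ref{main}}
We begin with an integration by parts on the group.

\begin{lemma}\label{ibp}
Let $\by\in\mathbb{C}^n$ and $Y=U\diag(\by)U^*$. For $i\ne l$,
$$
\la Y_{ii}-Y_{ll}\ra=N(a_i-a_l)\la X_{il}Y_{li}\ra .
$$
\end{lemma}

\begin{proof}
By linearity we may take $\by$ real. Multiply $U$ on the left by $\exp(t(E_{il}-E_{li}))$, where the $E_{il}$ are the matrix units. At $t=0$, the derivative of $\Re Y_{il}$ is $Y_{ll}-Y_{ii}$ and that of $\Tr(AX)$ is $2(a_i-a_l)\Re X_{il}$. The invariance of $dU$ gives
$$
\la Y_{ii}-Y_{ll}\ra=2\theta N(a_i-a_l)\la\Re X_{il}\,\Re Y_{il}\ra .
$$
This is the claim for $\beta=1$. For $\beta=2$, the weight is unchanged if row $i$ of $U$ is multiplied by a phase, or if $U$ is replaced by $\bar U$. Hence $\la\Re X_{il}\,\Re Y_{il}\ra=\frac12\la X_{il}Y_{li}\ra$.
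\end{proof}

Now freeze $\ba^{>1}$ and $\bb$, and let the largest eigenvalue $a_1=s>a_2$ vary. The $P_{ij}$ become functions of $s$. Define
\begin{gather*}
u(s)=I_N\big((s,\ba^{>1}),\bb\big)\prod_{l>1}(s-a_l)^\theta,\\
v_j(s)=u(s)P_{1j}(s),\qquad w_j(s)=\sum_{l>1}\frac{P_{lj}(s)}{s-a_l}.
\end{gather*}

\begin{lemma}\label{ode}
The functions $v_j$ and $w_j$ are nonnegative, $u=\sum_jv_j$, and
\begin{equation}\label{system}
v_j'=\theta Nb_j\,v_j+\theta\,u\,w_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be the orthogonal projection on the $j$-th column of $U$, so that $XY=b_jY$. Take the mean of the $(1,1)$ entry of this identity and apply Lemma \ref{ibp}:
$$
b_jP_{1j}=\la X_{11}|U_{1j}|^2\ra+\frac1N\sum_{l>1}\frac{P_{1j}-P_{lj}}{s-a_l}.
$$
On the other hand $(I_NP_{1j})'=\theta NI_N\la X_{11}|U_{1j}|^2\ra$. The factor $\prod_{l>1}(s-a_l)^\theta$ absorbs the terms $P_{1j}/(s-a_l)$, and \eqref{system} follows.
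\end{proof}

The next lemma is the main step.

\begin{lemma}\label{growth}
Assume (\ref{A1}) and $b_1\to b$. If $\limsup a_2<s_0<s_1$, then
$$
\frac1{\theta N}\log\frac{u(s_1)}{u(s_0)}\longrightarrow\int_{s_0}^{s_1}\max(b,\omega(s))\,ds .
$$
\end{lemma}

\begin{proof}
For $y>b$ and $N$ large, set
$$
\ell(s)=\sum_j\frac{v_j(s)}{y-b_j},\qquad G_N(s,y)=\frac1N\sum_j\frac{w_j(s)}{y-b_j}.
$$
The ratio $\ell/u$ lies between two positive constants independent of $N$. By \eqref{system},
\begin{equation}\label{lyap}
\ell'=\theta N\big[\,y\,\ell-(1-G_N(s,y))\,u\,\big].
\end{equation}
The number $G_N(s,y)$ is the integral of $(x,x')\mapsto1/((s-x)(y-x'))$ against $\pi_N$, with the first row removed. That row has mass $1/N$, and the rest of $\pi_N$ stays away from the poles. By Proposition \ref{coupling} and Remark \ref{unif}, $G_N(s,y)\to G(s,y)$ uniformly for $s\in[s_0,s_1]$.

Let $s_0\le s<s'\le s_1$. We derive three bounds, valid for large $N$, with constants independent of $N$.

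If $y>\max(b,\omega(s))$, then $G(\cdot,y)<1$ on $[s,s']$. So $\ell'\le\theta Ny\ell$ there, and
$$
u(s')\le C\,e^{\theta Ny(s'-s)}u(s).
$$

If $b<y<\omega(s')$, then $G(\cdot,y)>1$ on $[s,s']$. So $\ell'\ge\theta Ny\ell$ there, and
$$
u(s')\ge c\,e^{\theta Ny(s'-s)}u(s).
$$

Finally, on a neighbourhood of $[s_0,s_1]$ we have $|u'/u|\le CN$ by \eqref{lip}, and $w_1\ge c(1-P_{11})$. Thus \eqref{system} gives $P_{11}'\ge-CNP_{11}+c$ with new constants, whence $P_{11}\ge c/N$ on $[s_0,s_1]$. As $v_1'\ge\theta Nb_1v_1$, we obtain
$$
u(s')\ge v_1(s')\ge\frac cN\,e^{\theta Nb_1(s'-s)}u(s).
$$

Consequently every limit point of $\frac1{\theta N}\log(u(s')/u(s))$ lies between $(s'-s)\max(b,\omega(s'))$ and $(s'-s)\max(b,\omega(s))$. Sum over a subdivision of $[s_0,s_1]$ and let its mesh tend to zero.
\end{proof}

It remains to fix a constant of integration.

\begin{lemma}\label{sandwich}
Let $\xi$ be uniform on the unit sphere of $\R^n$ or $\mathbb{C}^n$, according to $\beta$, and let $Q=\sum_j(b_1-b_j)|\xi_j|^2$. Then
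$$
\E e^{-\theta N(a_1-a_n)Q}\le e^{-\theta Na_1b_1}\frac{I_N(\ba,\bb)}{I_N(\ba^{>1},\bb^{>1})}\le\E e^{-\theta N(a_1-a_2)Q}.
$$
\end{lemma}

\begin{proof}
Condition on $\xi=U^*e_1$. This gives
$$
I_N(\ba,\bb)=\E\big[e^{\theta Na_1(b_1-Q)}I_N(\ba^{>1},\by)\big],
$$
where $\by$ is the spectrum of the compression of $B$ to $\xi^\perp$. Interlacing gives $y_j\ge b_{j+1}$, and taking traces gives $\sum_j(y_j-b_{j+1})=Q$. By \eqref{lip} in the second argument, the ratio $I_N(\ba^{>1},\by)/I_N(\ba^{>1},\bb^{>1})$ lies between $e^{\theta Na_nQ}$ and $e^{\theta Na_2Q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider first $k=1$ and set
$$
F_N(s,t)=\frac1{\theta N}\log\frac{I_N\big((s,\ba^{>1}),(t,\bb^{>1})\big)}{I_N(\ba^{>1},\bb^{>1})}.
$$
These functions are locally Lipschitz, uniformly in $N$, by \eqref{lip}. They are locally bounded by Lemma \ref{sandwich}. From any subsequence we may extract a further one along which $F_N\to F$ locally uniformly, $a_2\to\alpha\ge r_\mu$ and $b_2\to\alpha'\ge r_\nu$.

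For $s>\alpha$ we have $\frac1N\sum_{l>1}\log(s-a_l)\to L_\mu(s)$. Lemma \ref{growth} and \eqref{dJ} then show that $F-J$ does not depend on $s$ in the quadrant $(\alpha,\infty)\times(\alpha',\infty)$. By symmetry it does not depend on $t$ either.

Take $s=t=M>K+1$ in Lemma \ref{sandwich}. Then $Q$ lies between $(M-K)(1-|\xi_1|^2)$ and $(M+K)(1-|\xi_1|^2)$, so \eqref{beta} gives
$$
F(M,M)=M^2-1-2\log M+O(1/M).
$$
The same expansion holds for $J(M,M)$, since $\cA(M,M)=0$ for large $M$. Hence $F=J$ on the quadrant.

Applying this to sequences with $\alpha=r_\mu$ and $\alpha'=r_\nu$ shows that $J$ has a locally Lipschitz extension. In general, $F=J$ on the closed quadrant by continuity. This quadrant contains all limit points of $(a_1,b_1)$, so $F_N(a_1,b_1)-J(a_1,b_1)\to0$.

For $k=o(N)$, write the ratio in \eqref{peel} as a product of $k$ ratios, each deleting one pair. For any choice of $i_N<k$, the vectors $\ba^{>i_N}$ and $\bb^{>i_N}$ satisfy (\ref{A1}). The $k$ errors therefore tend to zero uniformly.
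\end{proof}

\section{More insight on the phase transition}\label{s:fine}

By \eqref{dJ}, $\partial_a\partial_bJ$ equals $1$ on $\{G<1\}$ and $0$ on $\{G>1\}$. The two outliers thus interact only in the first region. The next theorem explains this in terms of eigenvectors and sharpens \eqref{peel} there.

\begin{theo}\label{fine}
Assume (\ref{A1}), $a_1\to a>\limsup a_2$ and $b_1\to b>\limsup b_2$.
\begin{enumerate}
\item If $G(a,b)>1$, then $\max_j\la|U_{1j}|^2\ra=O(1/N)$.
\item If $G(a,b)<1$, then $\la|U_{11}|^2\ra\to1-G(a,b)$ and
$$
\frac{I_N(\ba,\bb)}{I_N(\ba^{>1},\bb^{>1})}\sim
\frac{\Gamma(\theta n)}{\Gamma(\theta)(\theta N)^{\theta(n-1)}}\cdot
\frac{(1-G(a,b))^{\theta-1}\,e^{\theta Na_1b_1}}{\prod_{l>1}\big((a_1-a_l)(b_1-b_l)\big)^{\theta}} .
$$
\end{enumerate}
\end{theo}

\begin{rem}[A geometric criterion]
One has $G(a,b)<1$ if and only if, for some $\eta>0$ and almost every $t$, the support of $\rho_t$ lies below $(1-t)a+tb-\eta$. Indeed, by \eqref{G-flow}, for large $s$,
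$$
1-G(a+s,b+s)=\exp\Big(-\int(s-x)^{-2}\,m(dx)\Big),
$$
where $m$ is the law of $x-(1-t)a-tb$ under $\rho_t(dx)\,dt$. The integral continues analytically to a neighbourhood of $[0,\infty)$ exactly when $r_m<0$. So the eigenvectors localize when the straight line from $a$ to $b$ passes above the flow of the bulk.
\end{rem}

\begin{proof}
Let $\alpha=\limsup a_2$, and let $f_N(s)=\la X_{11}\ra$ as a function of $s=a_1$. Put
$$
\omega_N(s)=\frac{u'(s)}{\theta Nu(s)}=f_N(s)+\frac1N\sum_{l>1}\frac1{s-a_l}.
$$
The function $f_N$ is nondecreasing by convexity. Lemma \ref{growth} therefore implies that $\omega_N\to\max(b,\omega)$ locally uniformly on $(\alpha,\infty)$. Equation \eqref{system} reads
\begin{equation}\label{Pode}
P_{1j}'=-\theta N(\omega_N-b_j)P_{1j}+\theta w_j,\qquad 0\le w_j\le\frac1{s-a_2}.
\end{equation}

If $G(a,b)>1$, then $\omega_N-b_j\ge\delta>0$ near $a$, for all $j$ and large $N$. Integrating \eqref{Pode} proves (1).

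Assume now $G(a,b)<1$, and let $\delta=b-\limsup b_2>0$. We proceed in three steps.

\emph{Step 1: the overlaps.} Let $s_N\to s\ge a$. Then $G(\cdot,b)<1$ near $s$, so $\omega_N\to b$ uniformly there. For $j>1$, integrate \eqref{Pode} over $[s_N-\eta,s_N]$ with $\eta$ small, and change variable to $\tau=\theta N(s_N-s')$. For continuous $\varphi$ this gives
\begin{multline*}
\sum_{j>1}\varphi(b_j)P_{1j}(s_N)=O(e^{-cN})\\
+\int_0^{\theta N\eta}\frac1N\sum_{j>1}\varphi(b_j)\,w_j\Big(s_N-\frac\tau{\theta N}\Big)e^{-\tau(b-b_j+o(1))}\,d\tau ,
\end{multline*}
where the $o(1)$ is uniform. The integrand is at most $Ce^{-\delta\tau/2}$. Proposition \ref{coupling} and dominated convergence yield
\begin{equation}\label{profile}
\sum_{j>1}\varphi(b_j)P_{1j}(s_N)\longrightarrow\int\frac{\varphi(y)\,\pi(dx,dy)}{(s-x)(b-y)} .
\end{equation}
Taking $\varphi=1$ gives $P_{11}(s_N)\to1-G(s,b)$. Next apply \eqref{profile} with the roles of $\ba$ and $\bb$ exchanged, and with $\varphi(x)=1/(s-x)$. This gives $w_1(s_N)\to-\partial_sG(s,b)$.

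\emph{Step 2: a bound for large $s$.} Choose $s_0>a$ with $g_\mu(s_0)<\delta/4$. For large $N$, all $s\ge s_0$ and all $j>1$, we have $\omega_N(s)-b_j\ge f_N(s_0)-b_j\ge\delta/2$. Summing \eqref{Pode} over $j>1$ gives
$$
(1-P_{11})'\le-\frac{\theta N\delta}2(1-P_{11})+\frac{\theta n}{s-a_2}.
$$
Hence, for $s\ge s_0+1$ and with $C$ independent of $N$,
\begin{equation}\label{tail}
1-P_{11}(s)\le\frac C{s-a_2},\qquad w_1(s)\le\frac{1-P_{11}(s)}{s-a_2}\le\frac C{(s-a_2)^2}.
\end{equation}

\emph{Step 3: integration from infinity.} Let $p(s)=v_1(s)e^{-\theta Nb_1s}$. By \eqref{system}, $p'/p=\theta w_1/P_{11}$. By Step 1 this converges locally uniformly to $\theta\,\partial_s\log(1-G(s,b))$, and \eqref{tail} dominates it at infinity. Thus
$$
p(a_1)/p(\infty)\longrightarrow(1-G(a,b))^\theta .
$$
To compute $p(\infty)$, fix $N$. The vector $(|\xi_j|^2)$ has the Dirichlet law with all parameters equal to $\theta$. So, as $s\to\infty$,
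$$
\E e^{-\theta NsQ}\sim\frac{\Gamma(\theta n)}{\Gamma(\theta)}\prod_{j>1}\big(\theta Ns(b_1-b_j)\big)^{-\theta}.
$$
Lemma \ref{sandwich} and \eqref{tail} then give
$$
p(\infty)=\frac{\Gamma(\theta n)}{\Gamma(\theta)(\theta N)^{\theta(n-1)}}\,I_N(\ba^{>1},\bb^{>1})\prod_{j>1}(b_1-b_j)^{-\theta}.
$$
We conclude by writing $u(a_1)=e^{\theta Na_1b_1}p(a_1)/P_{11}(a_1)$.
\end{proof}

\section{The LDP for the largest eigenvalues of coupled matrices}\label{s:ldp}

\subsection{Assumptions and main result}
Consider a finite graph without loops, in which each edge $e=uv$ has a coupling $c_e>0$. Every vertex $v$ carries an ordered vector $\lambda^v\in\R^n$. The vertices are split into a set $\cW$ of \emph{sources}, where $\lambda^v$ is deterministic, and a set $\cV$ where it is random. Let $\PP_N$ be the law with density proportional to
\begin{equation}\label{law}
\prod_{v\in\cV}\Big(\prod_{i<j}(\lambda_i^v-\lambda_j^v)^\beta\,e^{-\theta N\sum_iV_v(\lambda^v_i)}\Big)\prod_{e=uv}I_N(c_e\lambda^u,\lambda^v).
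\end{equation}
If the graph is a tree and the sources are leaves, this is the law of the eigenvalues in the matrix model
$$
\exp\Big(-\theta N\Tr\Big[\sum_{v\in\cV}V_v(M_v)-\sum_{e=uv}c_eM_uM_v\Big]\Big)\prod_{v\in\cV}dM_v .
$$
A single edge gives the two-matrix model or the external source model. We write $x_l=(\lambda_l^v)_{v\in\cV}$ for the vector of $l$-th largest eigenvalues. Inequalities and the operation $\vee$ on vectors are taken coordinatewise.

\begin{assump}\label{A2}
Each $V_v$ is locally Lipschitz, and $V_v(x)/x^2\to\infty$ as $|x|\to\infty$. The sources are uniformly bounded, and their empirical measures converge to limits $\rho_v$, $v\in\cW$. For each $l$, the vector $(\lambda^v_l)_{v\in\cW}$ converges to some $s_l$. There is $k_0\ge0$ such that $s_l=s_\infty:=(r_{\rho_v})_{v\in\cW}$ for $l>k_0$.
\end{assump}

\begin{assump}\label{A3}
The functional
$$
\mathcal F=\sum_{v\in\cV}\Big(\int V_v\,d\rho_v-\Sigma(\rho_v)\Big)-\sum_{e=uv}\cI\big((c_e)_*\rho_u,\rho_v\big)
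$$
has exactly one minimizer $(\rho_v)_{v\in\cV}$ among compactly supported probability measures.
\end{assump}

Let $r=(r_{\rho_v})_{v\in\cV}$. For $e=uv$, let $J_e(x,y)=J(c_ex,y)$, where $J$ is built from $(c_e)_*\rho_u$ and $\rho_v$. For $x\ge r$ and $l\in\{1,2,\dots,\infty\}$, define
\begin{equation}\label{Phi}
\Phi_l(x)=\sum_{v\in\cV}\big(V_v(x^v)-2L_{\rho_v}(x^v)\big)-\sum_{e=uv}J_e(x^u,x^v),
\end{equation}
where the coordinates indexed by $\cW$ are those of $s_l$.

\begin{assump}\label{A4}
$\Phi_\infty(x)>\Phi_\infty(r)$ for every $x\ge r$ with $x\neq r$.
\end{assump}

This is the non-criticality condition that is already used for a single matrix \cite{BoG}. It forces $L_{\rho_v}(r^v)$ to be finite, so the $\Phi_l$ are continuous. They tend to infinity with $|x|$, because $J_e$ grows at most quadratically by \eqref{lip}.

\begin{theo}\label{ldp}
Let $n=N$ and assume (\ref{A2}), (\ref{A3}) and (\ref{A4}). For every $k\ge\max(k_0,1)$, the law of $(x_1,\dots,x_k)$ under $\PP_N$ satisfies the LDP at speed $N$. Its good rate function equals
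$$
\theta\Big(\sum_{l=1}^k\Phi_l(x_l)-\min_{y_1\ge\dots\ge y_k\ge r}\sum_{l=1}^k\Phi_l(y_l)\Big)
$$
if $x_1\ge\dots\ge x_k\ge r$, and $+\infty$ otherwise.
\end{theo}

\subsection{Confinement and convergence to the edges}
In this subsection $n/N\to1$. Let $\mathcal B_K$ be the event that all eigenvalues lie in $[-K,K]$.

\begin{lemma}\label{confine}
Under (\ref{A2}), $\limsup_N\frac1N\log\PP_N(\mathcal B_K^c)\to-\infty$ as $K\to\infty$.
\end{lemma}

\begin{proof}
Forget the ordering. Condition on all the eigenvalues except one, attached to the vertex $v$, and let $y_i$ denote the other eigenvalues at $v$. We bound the conditional density at a large point $x$, on the event that all other eigenvalues have modulus at most $|x|$. To do so we compare with the points $t\in[-1,1]$.

Replacing $x$ by $t$ changes each $\log I_N$ by at most $CNx^2$, by \eqref{lip}. We have $|x-y_i|\le(1+|x|)(1+|y_i|)$, while Jensen's inequality gives
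$$
\int_{-1}^1\prod_i|t-y_i|^\beta\,dt\ge e^{-CN}\prod_i(1+|y_i|)^\beta .
$$
The conditional density is thus at most $\exp(-\theta N(V_v(x)-Cx^2))$. Integrate over $|x|>K$ and sum over the eigenvalues.
\end{proof}

Fix $K$ so large that $\PP_N(\mathcal B_K)\to1$ and that $(-K,K)$ contains the supports of all the $\rho_v$. Combine the LDP of \cite{BG} for the log-gas with \eqref{GZ} and Varadhan's lemma. Conditionally on $\mathcal B_K$, the empirical measures then satisfy the LDP at speed $N^2$ with rate $\theta(\mathcal F-\min\mathcal F)$. By (\ref{A3}) there is a sequence $\eta_N\to0$, with $\eta_N\ge1/N$, such that
\begin{equation}\label{Omega}
\PP_N(\mathcal B_K\setminus\Omega_N)\le e^{-N^{3/2}}
\end{equation}
for large $N$. Here $\Omega_N\subset\mathcal B_K$ is the event that every empirical measure is within Wasserstein distance $\eta_N$ of its limit $\rho_v$.

Uniformly on $\Omega_N$, we have $x_1\ge r-o(1)$ and
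\begin{equation}\label{usc}
\frac1N\sum_{i>1}\log(y-\lambda_i^v)\le L_{\rho_v}(y\vee r^v)+o(1)\qquad\text{for }\lambda_1^v\le y\le K .
\end{equation}
To see \eqref{usc}, bound $\log(y-\lambda)$ by $\log\max(y+h-\lambda,h)$, use weak convergence, and let $h\to0$.

\begin{prop}\label{stick}
Assume (\ref{A2}) with $k_0=0$, (\ref{A3}) and (\ref{A4}). Then $x_1\to r$ in probability.
\end{prop}

A priori there could be $o(N)$ outliers, and the error $o(k)$ in \eqref{peel} would then exceed the cost of a single one. The proof gets around this by comparing the top $j$ eigenvalues with the $(j+1)$-th one, for all $j$ at once, with summable errors.

\begin{proof}
Let $m=\lceil N\sqrt{\eta_N}\,\rceil=o(N)$. Then $x_{m+1}\to r$ uniformly on $\Omega_N$. Fix $\eps\in(0,\frac12)$. The constants $C$ below do not depend on $\eps$, and $|\cdot|$ is the $\ell^1$ norm.

\emph{Step 1: a one-sided estimate.} Let
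$$
\tilde J_e(x,y)=\delta^{-2}\int_{[0,\delta]^2}J_e(x+\sigma,y+\sigma')\,d\sigma\,d\sigma' .
$$
Put $\tilde J(x)=\sum_{e=uv}\tilde J_e(x^u,x^v)$, with the sources set to $s_\infty$. Choose $\delta$ so small that on $[-K,K]^{\cV}$ this differs by at most $\eps$ from the corresponding sum of the $J_e$.

Let $H(\lambda)=\sum_e\log I_N(c_e\lambda^u,\lambda^v)$. Let $\lambda^{(j)}$ be the configuration in which $x_1,\dots,x_j$ are all replaced by $x_{j+1}$, and let $D_j=\sum_{l\le j}|x_l-x_{j+1}|$. We claim that for large $N$, on $\Omega_N$ and for all $j\le m$,
\begin{equation}\label{oneside}
H(\lambda)-H(\lambda^{(j)})\le\theta N\Big(\sum_{l\le j}\big(\tilde J(x_l)-\tilde J(x_{j+1})\big)+\eps D_j\Big).
\end{equation}
Consider one edge, with spectra $\ba$ and $\bb$, and suppose that $\ba$ is random. Follow the path $t\mapsto\ba\wedge t$ for $a_{j+1}\le t\le a_1$. At time $t$, the $i\le j$ coordinates with $a_l>t$ move together.

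By convexity, the derivative of $\log I_N$ along the path is at most the difference quotient obtained by raising these $i$ coordinates by $\delta$. This move preserves the order and does not change the other coordinates. Apply Theorem \ref{main} with $k=i$ before and after it. The derivative is then at most
$$
\theta N\sum_{l\le i}\Big(\frac{J_e(t+\delta,b_l)-J_e(t,b_l)}\delta+o(1)\Big)\le\theta N\sum_{l\le i}\big(\partial_1\tilde J_e(t,b_l)+o(1)\big).
$$
The $o(1)$ is uniform by Remark \ref{unif}. The last inequality holds because $J_e(t+\delta,b)-J_e(t,b)$ is nondecreasing in $b$, by \eqref{dJ}.

Integrate over $t$. If $\bb$ is random, lower it next in the same way. If $\bb$ is a source, then $b_l$ tends to the edge of its bulk uniformly in $l\le m$, and $\partial_1\tilde J_e$ is uniformly continuous on compact sets. In both cases, summing over the edges gives \eqref{oneside}.

\emph{Step 2: comparing the top $j$ eigenvalues with the next one.} For $h\ge0$ define
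$$
e_l(h)=\sum_{v\in\cV}V_v(\lambda_l^v)-\tilde J(x_l)-\frac2N\sum_{v\in\cV}\sum_{i>l}\log(\lambda_l^v+h-\lambda_i^v).
$$
This is nonincreasing in $h$. Set
$$
e_l=e_l(0),\qquad \bar e_j=\frac1j\sum_{l\le j}e_l,\qquad t_j=\frac jN\log\frac{eN}j+\frac{\log N}N .
$$
We claim that for each $j\le m$ and each $h\in[j/N,\frac12]$, outside an event of probability at most $N^{-2}$, either $\Omega_N$ fails or
\begin{equation}\label{compare}
\bar e_j\le e_{j+1}(h)+\eps D_j/j+C(h+t_j).
\end{equation}
Given $(x_i)_{i>j}$, the density of $(x_1,\dots,x_j)$ is proportional to
$$
q=\exp\Big(-\theta N\sum_{l\le j}\big(e_l+\tilde J(x_l)-\tilde J(x_{j+1})\big)+H(\lambda)-H(\lambda^{(j)})\Big).
$$
On $\Omega_N$, \eqref{oneside} gives $q\le\exp(-\theta N(j\bar e_j-\eps D_j))$.

To bound $\int q$ from below, restrict each $\lambda_l^v$, $l\le j$, to the interval
$$
\lambda_{j+1}^v+h+\tfrac1N\,[\,2(j-l),\ 2(j-l)+1\,].
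$$
This set has volume $N^{-j|\cV|}$. On it, the following estimates hold.
\begin{itemize}
\item[-] By \eqref{lip} and (\ref{A2}), $H$ and the potential terms differ from their values at $\lambda^{(j)}$ by at most $CNj(h+j/N)$.
\item[-] For $l<l'\le j$ we have $\lambda_l^v-\lambda_{l'}^v\ge(l'-l)/N$. The logarithms of these gaps sum to at least $-j^2\log(eN/j)$.
\item[-] For $l\le j<i$ we have $\lambda_l^v-\lambda_i^v\ge\lambda_{j+1}^v+h-\lambda_i^v\ge1/N$.
\end{itemize}
Hence $\int q\ge\exp\big(-\theta Nj(e_{j+1}(h)+C(h+t_j))\big)$. The configurations allowed by $\Omega_N$ have volume at most $(2K)^{j|\cV|}$. Since $Njt_j\ge j\log N$, increasing $C$ proves \eqref{compare}.

\emph{Step 3: summation.} With probability tending to one, $\Omega_N$ occurs and \eqref{compare} holds for all $j<m$ with $h=j/N$, and for $j=m$ with $h=\eps$. Then, for $j<m$,
$$
\bar e_j-\bar e_{j+1}=\frac{\bar e_j-e_{j+1}}{j+1}\le\frac{\eps D_j}{j(j+1)}+\frac{Ct_j}{j+1}.
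$$
Since $D_j=\sum_{i\le j}i\,|x_i-x_{i+1}|$, we have
$$
\sum_{j<m}\frac{D_j}{j(j+1)}\le\sum_{i<m}|x_i-x_{i+1}|\le2K|\cV| .
$$
Also $\sum_{j<m}t_j/(j+1)\to0$, because $m=o(N)$. Therefore
$$
e_1\le\bar e_m+C\eps+o(1)\le e_{m+1}(\eps)+C\eps+o(1).
$$
As $x_{m+1}\to r$ and each $L_{\rho_v}$ is increasing, $e_{m+1}(\eps)\le\Phi_\infty(r)+\eps+o(1)$. By \eqref{usc}, $e_1\ge\Phi_\infty(x_1\vee r)-\eps-o(1)$. Thus $\Phi_\infty(x_1\vee r)\le\Phi_\infty(r)+C\eps$ with probability tending to one. Since $\eps$ is arbitrary, (\ref{A4}) concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{ldp}}
By Lemma \ref{confine}, it is enough to prove the LDP conditionally on $\mathcal B_K$ for every large $K$, with the rate function restricted to $[-K,K]$.

Let $\mathbb{Q}_N$ be the law \eqref{law} with $n=N-k$, where the $k$ largest eigenvalues of each source are deleted. Since $k\ge k_0$, Proposition \ref{stick} applies to $\mathbb{Q}_N$. On $\mathcal B_K$, the density of $x=(x_1,\dots,x_k)$ under $\PP_N$ is proportional to
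$$
p_N(x)=\int_{\mathcal B_K}W_N(x,\lambda)\,\mathbb{Q}_N(d\lambda),
$$
where $W_N$ is the ratio of the two expressions \eqref{law}. It vanishes unless $x_1\ge\dots\ge x_k$ and $x_k$ dominates the largest eigenvalues of $\lambda$.

Lemma \ref{sandwich} gives $W_N\le e^{CN}$. By \eqref{Omega}, the complement of $\Omega_N$ therefore contributes less than any exponential in $N$. On $\Omega_N$, Theorem \ref{main} gives, uniformly in $x$,
\begin{multline*}
\frac{\log W_N}{\theta N}=\sum_{l\le k}\Big(\sum_{e=uv}J_e(x_l^u,x_l^v)-\sum_{v\in\cV}V_v(x_l^v)\Big)\\
+\frac2N\sum_{l\le k}\sum_{v\in\cV}\Big(\sum_i\log(x_l^v-\lambda_i^v)+\sum_{l<l'\le k}\log(x_l^v-x_{l'}^v)\Big)+o(1).
\end{multline*}
Here the source coordinates of $x_l$ are those of $s_l$.

For the upper bound, $W_N$ vanishes on $\Omega_N$ unless $x_k\ge r-o(1)$. In that case \eqref{usc} yields
$$
W_N\le\exp\Big(-\theta N\sum_l\Phi_l(x_l\vee r)+o(N)\Big).
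$$
For the lower bound, suppose that $x_1>\dots>x_k>r$ strictly in every coordinate. By Proposition \ref{stick}, with $\mathbb{Q}_N$-probability tending to one, $\Omega_N$ occurs and the eigenvalues of $\lambda$ stay at a fixed positive distance below $x_k$. On this event $\frac1{\theta N}\log W_N\to-\sum_l\Phi_l(x_l)$, locally uniformly in $x$.

Such points $x$ are dense in the domain of the rate function, and the $\Phi_l$ are continuous. So the measures $p_N(x)\,dx$ satisfy the large deviation upper and lower bounds with exponent $\theta\sum_l\Phi_l$. Dividing by their total mass proves the theorem. \qed

\section{Examples}\label{s:ex}

\subsection{Finite and sublinear rank}
If $\mu=\delta_0$, then $\pi=\delta_0\otimes\nu$ and $G(a,b)=g_\nu(b)/a$. Formula \eqref{def-J} becomes
$$
J(a,b)=ay-1-\log a-L_\nu(y),\qquad y=\max(b,\omega(a)),
$$
where $\omega(a)=g_\nu^{-1}(a)$ whenever this inverse exists. If $A\ge0$ has rank $k=o(N)$, the denominator in \eqref{peel} equals $1$. We recover the asymptotics of \cite{GM05,GH,HK} for bounded spectra.

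\subsection{Two semicircular bulks}
Let $\mu$ and $\nu$ be centered semicircle laws with variances $\sigma_1^2$ and $\sigma_2^2$. Let $\gamma>0$ solve $\gamma(1+\gamma)=\sigma_1^2\sigma_2^2$. Two jointly Gaussian invariant matrices with these variances and with covariance $\gamma$ form a two-matrix model with coupling $1$. Hence $\pi$ is given by the mixed moments of a semicircular pair with covariance $\gamma$. Expanding the resolvents in Chebyshev polynomials gives
$$
G(a,b)=\frac{g_\mu(a)g_\nu(b)}{1-\gamma\,g_\mu(a)g_\nu(b)} .
$$
The transition takes place on the curve $(1+\gamma)g_\mu(a)g_\nu(b)=1$.

\subsection{The two-matrix model}
Take a single edge with $c_e=1$ and no source. Then \eqref{Phi} reads
\begin{equation}\label{Phi2}
\Phi(x,y)=V_1(x)+V_2(y)-xy-L_{\rho_1}(x)-L_{\rho_2}(y)+\cA(x,y)+1 .
\end{equation}
Without the area term, this is the effective action of \cite{KK}. The area term matters near the edges, where it cancels the interaction $-xy$.

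\begin{prop}\label{convex}
Let $V_1$ and $V_2$ be of class $C^2$, with $V_i(x)/x^2\to\infty$. Suppose that $V_i''\ge\kappa_i>0$ and $\kappa_1\kappa_2>1$. Then (\ref{A3}) and (\ref{A4}) hold. Consequently the pair of largest eigenvalues of $M_1$ and $M_2$ satisfies the LDP at speed $N$ with good rate function $\theta(\Phi-\Phi(r))$ on $\{x\ge r\}$.
\end{prop}

\begin{proof}
The law of $(M_1,M_2)$ is strongly log-concave, with a constant of order $N$. It remains so when conditioned on the convex event $\mathcal B_K$. The argument of Step 1 in Appendix \ref{app} shows that $\mathcal F$ has a unique minimizer on $[-K,K]$. By Lemma \ref{confine}, this minimizer does not depend on $K$ large. This is (\ref{A3}).

Next we show that $\Phi(r)\le\Phi(z)$ for $z>r$. In each $\rho_i$, replace the top mass $\eps$ by a mass $\eps$ spread uniformly on $[z^i,z^i+\eps]$. Apply Theorem \ref{main} to quantile approximations, with $k=\lfloor\eps N\rfloor$ and with $N\to\infty$ fast enough as $\eps\to0$. By \eqref{GZ}, the term $\cI$ changes by $\eps(J(z)-J(r))+o(\eps)$.

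For any $h>0$, the energy $\Sigma(\rho_i)$ increases by at least $2\eps(L_{\rho_i}(z^i)-L_{\rho_i}(r^i+h))-o(\eps)$. Indeed, the removed mass lies between the remaining mass and $r^i$, and the self-energy of the added mass is $O(\eps^2\log\eps)$. Use the minimality of $(\rho_1,\rho_2)$, divide by $\eps$, and let $\eps\to0$ and then $h\to0$. This gives $\Phi(r)\le\Phi(z)$.

It remains to see that $\Phi$ is strongly convex, and by \eqref{Phi2} it suffices that $\cA$ be convex. The function $G$ is convex, so $\{G\le1\}$ is a convex set and $\omega$ is a convex function. The function $\cA$ is $C^1$ and vanishes on $\{G\le1\}$. At a point where $G(a,b)>1$, let $a'>a$ solve $\omega(a')=b$. The Hessian of $\cA$ is
$$
\begin{pmatrix}|\omega'(a)|&1\\1&1/|\omega'(a')|\end{pmatrix}.
$$
It is nonnegative because $|\omega'(a)|\ge|\omega'(a')|$. So $r$ is the only minimizer of $\Phi$, which is (\ref{A4}).
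\end{proof}

\appendix
\section{Proof of Proposition \ref{coupling}}\label{app}

Since $I_N(\ba,\bb)=I_n(\frac Nn\ba,\bb)$, we may assume $n=N$. Let $U$ have the law defining $\la\cdot\ra$. Let $W$ be an independent real symmetric or Hermitian matrix with density proportional to $e^{-\theta N\Tr W^2/2}$. For $0\le t\le1$, put
$$
Y_t=(1-t)A+tX+\sqrt{t(1-t)}\,W .
$$
For $0<t<1$, the terms in $\Tr(AX)$ cancel in the joint density of $(U,Y_t)$. So $Y_t$ has a density proportional to
\begin{equation}\label{densY}
\exp\Big(\theta N\Big[\frac{\Tr(AY)}t-\frac{\Tr Y^2}{2t(1-t)}\Big]\Big)\,I_N\Big(\by,\frac{\bb}{1-t}\Big),
\end{equation}
where $\by$ is the spectrum of $Y$.

\emph{Step 1: the spectral measure of $Y_t$.} Let $K'>K+1$. Then $\|Y_t\|\le K'$ with probability tending to one. Conditionally on this event, $\by$ has a density on the ordered vectors of $[-K',K']^N$ proportional to
\begin{equation}\label{densy}
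\Delta(\by)^\beta\,e^{-\theta N\sum_iy_i^2/(2t(1-t))}\,I_N\Big(\frac{\ba}t,\by\Big)\,I_N\Big(\by,\frac{\bb}{1-t}\Big),
\end{equation}
where $\Delta(\by)=\prod_{i<j}(y_i-y_j)$. By \cite{BG}, \eqref{GZ} and Varadhan's lemma, the empirical measure of $\by$ satisfies the LDP at speed $N^2$ with rate $\theta(S_t-\min S_t)$, the minimum being taken over measures on $[-K',K']$. The functional $S_t$ does not depend on $\beta$, so we may take $\beta=2$ to prove that its minimizer is unique.

For $\beta=2$, the spectra of the principal corners of $U\diag(\by)U^*$ under $dU$ are uniformly distributed on the Gelfand--Tsetlin polytope with top row $\by$ \cite{Bar}. The volume of this polytope is proportional to $\Delta(\by)$. For any fixed $\mathbf c$, the product $\Delta(\by)I_N(\mathbf c,\by)$ is therefore, up to a constant, the integral over the polytope of the exponential of a linear form in $\by$ and the lower rows. By Pr\'ekopa's theorem it is log-concave in $\by$. (This use of log-concavity is close to that in \cite{NS}.)

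Thus \eqref{densy} is strongly log-concave, with a constant of order $N$. For a $1$-Lipschitz $f$, the statistic $\frac1N\sum_if(y_i)$ then deviates from its mean by $\eps$ with probability at most $2e^{-c\eps^2N^2}$. Suppose that $S_t$ had two minimizers, and choose $f$ separating them. By the LDP, arbitrarily small neighbourhoods of each would have probability $e^{-o(N^2)}$, which is a contradiction.

Hence, for $\beta=1$ and $\beta=2$, the spectral measure of $Y_t$ converges in probability to the unique minimizer $\rho_t$. Being this limit, $\rho_t$ does not depend on $K'$.

\emph{Step 2: a differential equation.} Let $z$ and $w$ lie in the upper half-plane. Write $\tau=\frac1N\Tr$ and
\begin{gather*}
z_t=(1-t)z+tw,\qquad D=(z-A)^{-1},\qquad R=(z_t-Y_t)^{-1},\\
\psi(t)=\E\,\tau(DR).
\end{gather*}
A direct computation gives
$$
\frac d{dt}(Y_t-z_t)=\frac{D^{-1}-R^{-1}}t-\frac W{2\sqrt{t(1-t)}} .
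$$
Gaussian integration by parts in $W$ then yields, uniformly in $t$,
\begin{equation}\label{app1}
(t\psi)'=\E\,\tau(DRD^{-1}R)-t\,\E\big[\tau(R)\tau(DR^2)\big]+O(1/N).
\end{equation}

Write the matrices in an eigenbasis of $Y_t$, and put $R_j=1/(z_t-y_j)$. Using $DD^{-1}=\mathrm{Id}$ and $R_j-R_m=(y_j-y_m)R_jR_m$, we get
$$
\tau(DRD^{-1}R)-\tau(R^2)=\frac1N\sum_{j,m}(y_j-y_m)A_{mj}D_{jm}\,R_j^2R_m .
$$
By \eqref{densY}, conditionally on $\by$ this eigenbasis has the law associated with $I_N(\by/t,\ba)$. Lemma \ref{ibp} gives
$$
(y_j-y_m)\,\E[A_{mj}D_{jm}\mid\by]=\frac tN\,\E[D_{jj}-D_{mm}\mid\by].
$$
Therefore
$$
\E\,\tau(DRD^{-1}R)=\E\,\tau(R^2)+t\,\E\big[\tau(DR^2)\tau(R)-\tau(R^2)\tau(DR)\big],
$$
and \eqref{app1} becomes
$$
(t\psi)'=\E\big[\tau(R^2)\big(1-t\,\tau(DR)\big)\big]+O(1/N).
$$

All these traces are bounded. By Step 1, $\tau(R^2)$ converges in probability to $q(t)=\int(z_t-x)^{-2}\rho_t(dx)$ for each $t\in(0,1)$. So $(1-t\psi)'+q\cdot(1-t\psi)\to0$ in $L^1(0,1)$, and
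$$
1-\int\frac{\pi_N(dx,dy)}{(z-x)(w-y)}=1-\psi(1)\longrightarrow\exp\Big(-\int_0^1q(t)\,dt\Big).
$$
A compactly supported measure on $\R^2$ is determined by this transform. Hence $\pi_N$ converges to a measure $\pi$ that depends only on $(\mu,\nu)$, and \eqref{G-flow} follows by analytic continuation. The marginals of $\pi$ are $\mu$ and $\nu$ because $(P_{ij})$ is doubly stochastic. \qed

\end{document}
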